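\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bg}{\mathbf g}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rs}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

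\title[Scattering and blow-up in $\chi^3$ media]{Scattering and finite time blow-up for a system of NLS in $\chi^3$ media without symmetry, decay, or mass resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44; 35Q55}
\keywords{Nonlinear Schr\"odinger systems, Scattering, Blow-up, Traveling waves, Virial estimates}

\begin{document}

\begin{abstract}
We consider the three-dimensional cubic Schr\"odinger system of third-harmonic generation, for all positive values of its parameters. We prove that every $H^1$ solution whose action is below that of a standing or traveling ground state either scatters in both time directions or blows up in finite time in both time directions. No symmetry, finite variance, or closeness to mass resonance is assumed. We also bound the time averages of the kinetic energy of an arbitrary solution in terms of its mass and energy. The proofs rest on a virial estimate in which the mass is grouped into moving balls, each carrying a multiplier transverse to its own momentum.
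\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the system
\begin{equation}\label{SNLS}
\left\{
\begin{aligned}
i\partial_t u+\Delta u-u&=-\Big(\frac19|u|^2+2|v|^2\Big)u-\frac13\overline u^2v,\\
i\gamma\partial_t v+\Delta v-\mu v&=-\big(9|v|^2+2|u|^2\big)v-\frac19u^3,
\end{aligned}
\right.
\end{equation}
for $\bu=(u,v):\R\times\R^3\to\mathbb C^2$, where $\gamma,\mu>0$. It describes a light beam coupled to its third harmonic in a Kerr medium, see \cite{OP}.

Each datum $\bu_0\in H^1$ generates a unique maximal solution on an interval $(-T_-,T_+)$, and the $H^1$ norm diverges at a finite endpoint (see \cite{OP,ADF}). Set
\begin{gather*}
M_\mu(\bu)=\|u\|_{L^2}^2+\mu\|v\|_{L^2}^2,\qquad K(\bu)=\|\nabla\bu\|_{L^2}^2,\qquad P(\bu)=\int\Nc(\bu)\,dx,\\
\Nc(\bu)=\frac1{36}|u|^4+\frac94|v|^4+|u|^2|v|^2+\frac19\RE(\overline u^3v).
\end{gather*}
Since $\frac1{36}|u|^4+|u|^2|v|^2\ge\frac13|u|^3|v|$, we have $\Nc(\bu)\sim|\bu|^4$. The flow conserves the mass, energy and momentum
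\[
M=M_{3\gamma},\qquad E=\frac12(K+M_\mu)-P,\qquad \Pi=\IM\int(\overline u\nabla u+\gamma\overline v\nabla v)\,dx.
\]
The system is Galilean invariant only in the \emph{mass-resonant} case $\gamma=3$. Let $\Sc(t)=(e^{it(\Delta-1)},e^{it(\Delta-\mu)/\gamma})$. A global solution \emph{scatters} if $\Sc(-t)\bu(t)$ converges in $H^1$ as $t\to+\infty$ and as $t\to-\infty$.

The threshold will be given by traveling waves $(e^{i\omega t}f(x-ct),e^{3i\omega t}g(x-ct))$. Call $(\omega,c)\in\R\times\R^3$ \emph{admissible} if $\omega+1>|c|^2/4$ and $\mu+3\gamma\omega>\gamma^2|c|^2/4$. For such a pair define
\begin{equation}\label{def-d}
Q=Q_{\omega,c}=K+M_\mu+\omega M-c\cdot\Pi,\qquad S=\frac12Q-P,\qquad d=\inf_{\bg\in H^1\setminus\{0\}}\frac{Q(\bg)^2}{16P(\bg)}.
\end{equation}
The form $Q$ is equivalent to the square of the $H^1$ norm, and the action $S$ is conserved. The number $d>0$ is the infimum of $S$ on the Nehari manifold, and it depends on $c$ only through $|c|$. It is attained by the profile $\Phi$ of a traveling wave, called a ground state, and $S(\Phi)=d$, $Q(\Phi)=4d$. This is due to Oliveira and Pastor \cite{OP} for $c=0$ (hence, by a boost, for $\gamma=3$) and to Li, Wang and Wang \cite{LWW} for $\gamma\ne3$. By \eqref{def-d},
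\begin{equation}\label{trap}
S\ge d-\frac{(Q-4d)^2}{16d}.
\end{equation}
Thus $Q-4d$ never vanishes, and keeps its sign, along a solution with $S<d$.

Our first result determines the behavior of all such solutions.

\begin{theorem}\label{main}
Let $\mu,\gamma>0$, let $(\omega,c)$ be admissible, and let $\bu_0\in H^1$ satisfy $S(\bu_0)<d$.
\begin{itemize}
\item[(i)] If $Q(\bu_0)<4d$, then the solution to \eqref{SNLS} is global and scatters.
\item[(ii)] If $Q(\bu_0)>4d$, then $T_-+T_+$ is finite. It is bounded in terms of $\mu,\gamma,\omega,c$ and the conserved quantities $M,E,\Pi$.
\end{itemize}
\end{theorem}

The level $d$ is optimal, because the wave generated by $\Phi$ neither scatters nor blows up. The theorem shows that the datum $\lambda\Phi$ scatters for $0<\lambda<1$ and blows up for $\lambda>1$.

Theorem \ref{main} contains the usual mass-energy formulation. Let $m_0$ be the mass of a ground state for $\mu=3\gamma$ and $(\omega,c)=(0,0)$. That ground state has $E=m_0$ and $K=3m_0$.

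\begin{corollary}\label{cor}
Let $\mu,\gamma>0$ and let $\bu_0\in H^1$ satisfy $E(\bu_0)M(\bu_0)<\frac12m_0^2$. If $K(\bu_0)M(\bu_0)<3m_0^2$, then the solution scatters. If $K(\bu_0)M(\bu_0)>3m_0^2$, or if $E(\bu_0)<0$, then it blows up in finite time in both directions.
\end{corollary}

These are the conditions of Ardila, Dinh and Forcella \cite[Theorems 1.1 and 1.2]{ADF}. They obtain scattering when, in addition, the datum is radial or $|\gamma-3|$ is small depending on the datum. They obtain blow-up when the datum is radial, or cylindrically symmetric with $x_3\bu_0\in L^2$. Blow-up for data of finite variance was shown in \cite{OP} for $\gamma=3$, $\mu=9$. Global existence in case (i) of Theorem \ref{main} was noted in \cite{LWW}.

Our second result is a step in the proof of blow-up, but it holds at every energy.

\begin{theorem}\label{apriori}
Let $\mu,\gamma>0$. Every $H^1$ solution on an interval $[t_*-2\tau,t_*+2\tau]$ satisfies
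\[
\int_{t_*-\tau}^{t_*+\tau}(K+P)(\bu(t))\,dt\le C\Big((E_++M)\tau+\frac{M^3}{\tau}\Big),
\]
where $E_+=\max\{E,0\}$ and $C=C(\mu,\gamma)$.
\end{theorem}

We now compare these results with the closest work on other equations. For the scalar cubic NLS, scattering below the ground state is due to Holmer and Roudenko \cite{HR} and to Duyckaerts, Holmer and Roudenko \cite{DHR}. Inui and Nishimura \cite{IN} recently proved non-radial scattering for a quadratic system in $\R^5$ without mass resonance; see also \cite{IKN}. Following Pausader \cite{Pau}, they apply to a minimal non-scattering solution a virial identity in the directions orthogonal to its momentum. We borrow this transversality, as well as the scaling in Lemma \ref{lem-var}, and one may expect their method to give the scattering part of Corollary \ref{cor} too. It does not address blow-up. There the solution is not known to be bounded, and it may consist of many pieces with different momenta.

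Finite time blow-up without symmetry or decay was proved for the scalar cubic NLS only very recently, by Yang \cite{Yang}. From that paper comes the idea of a bounded virial multiplier, adapted to the mass density and averaged logarithmically in a parameter. Yang's multiplier is built from one-dimensional marginals. Its time derivative contributes a term of good sign because the mass current is a multiple of the momentum density. For \eqref{SNLS} these two fields are $2\IM(\overline u\nabla u+3\overline v\nabla v)$ and $\IM(\overline u\nabla u+\gamma\overline v\nabla v)$. When $\gamma\ne3$ the corresponding term has no sign and can be as large as $K$.

We proceed instead as follows. At each time, a minimization problem groups the mass into disjoint balls whose radii are $L$ times their masses. On each ball we use a multiplier almost orthogonal to the momentum of that ball, so that moving the ball costs almost nothing. As $L$ increases the balls grow and merge, much as in the constructions of Jerrard \cite{Jer} and Sandier \cite{San} for Ginzburg--Landau vortices. The errors created at the boundaries and at the mergers are summable in $L$, and so their logarithmic average is small. The resulting estimate, Proposition \ref{key}, yields both scattering and blow-up.

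\subsection{Notations}
Constants denoted by $C$, or implicit in $\lesssim$ and $O(\cdot)$, depend at most on $\mu,\gamma$ unless stated otherwise. Balls are open, and $\lambda B$ is the concentric dilate of $B$. For a unit vector $e$ we set $\Rs_e=\mathrm{Id}-e\otimes e$ and $K_e^\perp(\bg)=K(\bg)-\|e\cdot\nabla\bg\|_{L^2}^2$. Matrices carry the Hilbert--Schmidt norm. A functional written without argument is evaluated at $\bu(t)$, and
\[
H=K+M+P.
\]

\subsection{Structure of the paper}
Section \ref{sec:pre} collects the tools, among them the construction of the balls. The virial estimate is proved in Section \ref{sec:vir}, and a scattering criterion in Section \ref{sec:crit}. The main results are deduced in Section \ref{sec:main}. Appendices \ref{app:A} and \ref{app:B} contain the proofs postponed from Section \ref{sec:pre}.

\section{Preliminary tools}\label{sec:pre}

\subsection{Small data theory}

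\begin{lemma}[{\cite[Lemma 2.1]{ADF}}]\label{lem-small}
Let $\bu$ be a global solution, bounded in $H^1$. There is $\epsilon_0>0$, depending on the bound, such that $\bu$ scatters forward in time if $\|\Sc(t-T)\bu(T)\|_{L^4_tL^6_x([T,\infty)\times\R^3)}<\epsilon_0$ for some $T>0$.
\end{lemma}

\subsection{Variational analysis}

\begin{lemma}\label{lem-var}
Let $\bg\in H^1$ and $|e|=1$, and put $Y_e(\bg)=Q(\bg)-K^\perp_e(\bg)+|c|\,|\Rs_e\Pi(\bg)|$. Then $Y_e(\bg)\ge0$ and $4dP(\bg)\le K_e^\perp(\bg)Y_e(\bg)$.
\end{lemma}

\begin{proof}
Assume $\bg\neq0$. Choose $c'=\pm|c|e$ with $c'\cdot\Pi(\bg)\ge0$, so that $c'\cdot\Pi(\bg)\ge c\cdot\Pi(\bg)-|c||\Rs_e\Pi(\bg)|$. Then $Y:=Q_{\omega,c'}(\bg)-K_e^\perp(\bg)\le Y_e(\bg)$, and $Y>0$ by admissibility. The scaling $\bg\mapsto\lambda\bg(\lambda\Rs_ex+(x\cdot e)e)$ preserves $Y$ and multiplies $P$ and $K^\perp_e$ by $\lambda^2$. As $|c'|=|c|$, \eqref{def-d} gives $16d\lambda^2P(\bg)\le(\lambda^2K_e^\perp(\bg)+Y)^2$. Take $\lambda^2=Y/K_e^\perp(\bg)$.
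\end{proof}

\subsection{A virial identity with Lipschitz multipliers}
The letter $N$ ranges over $1,2,4,\dots$. Fix smooth radial functions $\chi,\chi_N$ with values in $[0,1]$ such that $\chi=1$ for $|\xi|\le1$, $\chi=0$ for $|\xi|\ge2$, $\chi_1=\chi$, and $\chi_N(\xi)^2=\chi(\xi/N)^2-\chi(2\xi/N)^2$ for $N\ge2$. Let $T_N$ and $T_{\le N}$ be the Fourier multipliers with symbols $\chi_N$ and $\chi(\cdot/N)$, so that $\sum_NT_N^2=1$. Write
\[
\bu_N=T_N\bu,\qquad p_N=\IM(\overline u_N\nabla u_N+\gamma\overline v_N\nabla v_N).
\]

We use the following form of the Coifman--Meyer theorem \cite{CM}; see also \cite{Li}. Suppose that $|\partial^\alpha\sigma(\xi,\eta)|\le C_\alpha(|\xi|+|\eta|)^{-|\alpha|}$ for all $\alpha$, and that $\sigma(0,\eta)=0$. Then the operator $T_\sigma(b,f)=\iint e^{ix\cdot(\xi+\eta)}\sigma(\xi,\eta)\hat b(\xi)\hat f(\eta)\,d\xi d\eta$ satisfies
\begin{equation}\label{CM}
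\|T_\sigma(b,f)\|_{L^q}\le C_{\sigma,q}\|b\|_{\BMO}\|f\|_{L^q},\qquad1<q<\infty.
\end{equation}

Working with $\sum p_N$ in place of the momentum density removes the higher derivatives of the multiplier from the virial identity.

\begin{lemma}\label{lem-vir}
Let $\bu$ be an $H^1$ solution on a compact interval $I$, and let $a:\R^3\to\R^3$ be Lipschitz with compact support. Then, summing over $j,k$,
\[
\sum_N\int a\cdot\partial_tp_N=2\sum_N\int\partial_ja_k\RE(\partial_j\overline\bu_N\cdot\partial_k\bu_N)-2\int(\dv a)\Nc(\bu)+O\big(\|\nabla a\|_{\BMO}H\big).
\]
The series converge uniformly for $t\in I$ and $a$ in bounded subsets of $W^{1,\infty}$.
\end{lemma}

The proof is in Appendix \ref{app:B}.

\subsection{Clusters of point masses}\label{sec:clusters}
Let $\nu=\sum_jm_{\{j\}}\delta_{y_j}$ be a finite sum of positive point masses in $\R^3$. For a set $A$ of indices let $m_A$ be its mass and $x_A$ its center of mass. Given a \emph{level} $L>0$, put
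\[
f(A)=\sum_{j\in A}m_{\{j\}}|y_j-x_A|^2-\frac{L^2}3m_A^3,\qquad f(\emptyset)=0.
\]
A partition $\Pc$ of the indices is \emph{optimal} if it minimizes $\sum_{A\in\Pc}f(A)$. To each of its members $A$, called a cluster, we attach the ball $B=B(x_A,Lm_A)$. We write $m_B=m_A$, $x_B=x_A$ and $r_B=Lm_B$.

We assume that the masses are \emph{generic}, meaning that $\sum_{A\in\Pc}m_A^3$ takes different values on different partitions. The cost of a partition is affine in $L^2$. Hence the optimal partition is unique and locally constant in $L$ outside a finite set of \emph{critical} levels. At a critical level, the partitions $\Pc^-$ and $\Pc^+$ that are optimal just below and just above it are both optimal. Let $\Bc_L$ be the family of balls of the optimal partition (of $\Pc^+$ if $L$ is critical), and let $\Omega_L$ be their union. Sums $\sum_B$ are over $\Bc_L$.

\begin{lemma}\label{lem-cl}
\begin{itemize}
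\item[(a)] The balls of an optimal partition are pairwise disjoint.
\item[(b)] At a critical level $\Pc^-$ refines $\Pc^+$. Suppose that the cluster of $B$ is the union of those of $B_1,\dots,B_n$, which have masses $m_i$ and centers $x_i$. Then $B_i\subset B$ and
\begin{equation}\label{D}
D:=\sum_im_i|x_i-x_B|^2=\frac{L^2}3\Big(m_B^3-\sum_im_i^3\Big).
\end{equation}
\item[(c)] Let $\Gamma$ be the boundary of a ball of $\Bc_L$, or a point outside $\Omega_L$. Then $\nu\{\dist(\cdot,\Gamma)\le s\}\lesssim s/L$ for all $s>0$.
\end{itemize}
\end{lemma}

We call the situation in (b), with $n\ge2$, a \emph{merger}. For a merger we label the balls so that $m_1$ is the largest mass, and set
\[
\theta_i=m_i/m_B,\qquad\delta=1-\theta_1,\qquad G=B\setminus\textstyle\bigcup_iB_i.
\]
Since $\delta\le1-\sum\theta_i^3\le3\delta$, \eqref{D} gives
\begin{equation}\label{Dsim}
D\sim r_B^2\,\delta\,m_B.
\end{equation}
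By (a) and (b), any two balls, at any levels, are nested or disjoint.

Fix $\Lambda\ge3$. From now on we consider only levels in $[\Lambda,\Lambda^2]$ and mergers at levels in $(\Lambda,\Lambda^2)$. Put
\[
\ell=\log\Lambda,\qquad\langle F\rangle=\frac1\ell\int_\Lambda^{\Lambda^2}F(L)\frac{dL}L,\qquad\phi_N(x)=N^3(1+N|x|)^{-10}.
\]

\begin{lemma}\label{lem-av}
\begin{itemize}
\item[(a)] For every Borel function $h\ge0$,
\begin{equation}\label{sweep}
\ell\av{\sum_Br_B\int_{\partial B}h}+\sum_{\rm mergers}\int_Gh\le\int_{\R^3}h.
\end{equation}
\item[(b)] Let $O$ be a ball. Set $\kappa(L)=0$ if $O$ is contained in a ball of $\Bc_L$, and $\kappa(L)=|O\cap\Omega_L|/|O|$ otherwise. Then $\langle\kappa\rangle\lesssim1/\ell$. Consequently, for measurable coefficients $|c_B|\le1$,
\begin{equation}\label{bmo}
\Big\|\av{\sum_Bc_B\one_B}\Big\|_{\BMO}\lesssim\frac1\ell.
\end{equation}
\item[(c)] For $B\in\Bc_L$, $s>0$ and all $N$,
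\begin{equation}\label{shell}
\int_{\dist(x,\partial B)\le s}\nu*\phi_N\lesssim\frac sL,\qquad\int_{\partial B}\nu*\phi_N\lesssim\frac1L,\qquad\sup_{\R^3\setminus\Omega_L}\nu*\phi_N\lesssim\frac{N^2}L.
\end{equation}
\end{itemize}
\end{lemma}

Both lemmas are proved in Appendix \ref{app:A}. Their constants are absolute; in particular they do not depend on the number of points.

\section{Virial estimates}\label{sec:vir}

This section is devoted to the following estimate. The function $X$ in it measures the kinetic energy in the directions transverse to the local momentum.

\begin{proposition}\label{key}
Let $(\omega,c)$ be admissible and $\epsilon,H_0>0$. There is $C_*=C_*(\epsilon,H_0,\omega,c,\mu,\gamma)$ with the following property. Let $\bu$ be an $H^1$ solution on $I=[t_0,t_1]$, and set
\[
\Hc=\int_IH\,dt,\qquad\Ec=\epsilon\Hc+C_*M^{3/2}\big(H(t_0)^{1/2}+H(t_1)^{1/2}\big).
\]
Then there is a measurable function $X$ on $I$ such that $0\le X\le K$ and
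\begin{gather}
\Big|\int_I(X-2P)\,dt\Big|\le\Ec,\label{k1}\\
\int_I(3P-K)\,dt\le C\Hc^{1/2}\Big(\int_I(K-X)\,dt\Big)^{1/2}+\Ec,\label{k2}\\
4dP\le X(Q-X)+\epsilon\quad\text{at every time at which }H\le H_0.\label{k3}
\end{gather}
\end{proposition}

\subsection{Approximation by particles}
We may assume $\bu\ne0$. The parameter $\Lambda$ will be chosen independently of $\bu$ and $I$. We also use two truncation parameters $N_1$ and $R$, which may depend on $\bu$, $I$ and $\Lambda$. We write $o(1)$ for a quantity that tends to zero as $R\to\infty$ and then $N_1\to\infty$, uniformly in $t\in I$ and in the particles chosen below. With $\zeta=\chi(x/R)$, define
\[
p=\zeta\sum_{N\le N_1}p_N,\qquad\varrho=\zeta\sum_{N\le N_1}|\bu_N|^2,\qquad k=\sum_{N\le N_1}\big(N^2|\bu_N|^2+|\nabla\bu_N|^2\big).
\]
Then $p$ is $C^1$ in $(t,x)$, and
\begin{equation}\label{basic}
|p|^2\lesssim\varrho k,\qquad\int k\lesssim H,\qquad\int|p|\lesssim(MH)^{1/2}.
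\end{equation}

The density $\rho=|u|^2+3\gamma|v|^2$ solves $\partial_t\rho+\dv J=0$ with $J=2\IM(\overline u\nabla u+3\overline v\nabla v)$, and $\int|J|^2/\rho\lesssim K$. The superposition principle \cite[Theorem 8.2.1]{AGS} provides a measure of total mass $M$ on curves $y\in H^1(I;\R^3)$ whose marginal at time $t$ is $\rho(t)dx$, and for which the integral of $\int_I|\dot y|^2dt$ equals $\int_I\int|J|^2/\rho$. Restrict this measure to a compact subset of $H^1(I;\R^3)$ of almost full mass. Split that set into finitely many pieces of small diameter, replace each piece by a nearby polynomial curve, and decrease the masses slightly to make them generic. We obtain $\nu_t=\sum_jm_{\{j\}}\delta_{y_j(t)}$, of mass at most $M$, such that
\begin{gather}
\int_IW\,dt\lesssim\Hc,\qquad\text{where }W=\sum_jm_{\{j\}}|\dot y_j|^2,\label{W}\\
\rho(t)*\phi_N\le2\,\nu_t*\phi_N\qquad\text{for }t\in I,\ N\le N_1,\ |x|\le2R+3\Lambda^2M.\label{comp}
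\end{gather}
Indeed, $\phi_N$ is bounded and Lipschitz, so $\nu_t*\phi_N$ approximates $\rho(t)*\phi_N$ uniformly, and the latter is positive and continuous in $(t,x)$.

We apply Section \ref{sec:clusters} to $\nu_t$. All radii are at most $\Lambda^2M$. The kernels of the $T_N$ are rescaled Schwartz functions, so
\begin{equation}\label{ptw}
|\bu_N|^2+N^{-2}|\nabla\bu_N|^2+|T_N^2\bu|^2\lesssim\rho*\phi_N.
\end{equation}

\subsection{Estimates at a fixed time}

\begin{lemma}\label{lem-fix}
For every $B\in\Bc_L$, and every merger producing $B$,
\begin{gather}
r_B\int_{\partial B}|p|\lesssim\Big(m_Br_B\int_{\partial B}k\Big)^{1/2},\qquad\int_G|p|\lesssim\Big(\delta m_B\int_Gk\Big)^{1/2},\label{flux}\\
\int_B\varrho\lesssim m_B.\label{carl}
\end{gather}
Moreover,
\begin{equation}\label{capture}
\int_{\R^3\setminus\Omega_L}\Nc(\bu)\lesssim\frac HL+o(1).
\end{equation}
\end{lemma}

\begin{proof}
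Write $r=r_B$. By \eqref{comp} and \eqref{ptw}, $\zeta|p_N|\lesssim\min\{N\,\nu_t*\phi_N,\,k/N\}$ for $N\le N_1$. The ball $B_1\subset B$ has radius $(1-\delta)r$, so $G$ lies within distance $2\delta r$ of $\partial B$. Hence \eqref{shell} gives
\[
\int_G|p|\lesssim\sum_N\min\Big\{N\delta m_B,\frac1N\int_Gk\Big\}\lesssim\Big(\delta m_B\int_Gk\Big)^{1/2}.
\]
The bound on $\partial B$ follows in the same way from the second estimate in \eqref{shell}.

For \eqref{carl} we may assume that $B$ meets the support of $\zeta$, so that \eqref{comp} holds on $2B$. If $N\le1/r$, the values of $\nu_t*\phi_N$ on $\overline B$ are comparable, and $\partial B$ lies outside $\Omega_L$. By \eqref{shell} these frequencies contribute at most $C\sum_{N\le1/r}r^3N^2/L\lesssim m_B$. For $1/r<N\le N_1$ we split $\bu=\one_{2B}\bu+\one_{(2B)^c}\bu$. If there is such an $N$, then $N_1r>1$ and
\[
\sum_N\|T_N(\one_{2B}\bu)\|_{L^2}^2\lesssim\int_{2B}\rho\lesssim\int_{2B}\rho*\phi_{N_1}\lesssim\frac rL=m_B.
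\]
On $B$ we have $|T_N(\one_{(2B)^c}\bu)|^2\lesssim(Nr)^{-2}\rho*\phi_N$, and these terms also contribute $O(m_B)$.

Finally, let $g^2=\sum N^2|T_N^2\bu|^2$, so that $\int g^2\lesssim H$. For $x\notin\Omega_L$ with $|x|\le R$,
\[
\Big|\sum_{N\le N_1}T_N^2\bu(x)\Big|\lesssim\sum_N\min\{NL^{-1/2},g(x)/N\}\lesssim L^{-1/4}g(x)^{1/2}.
\]
This gives \eqref{capture}, because $\bu(I)$ is compact in $H^1$.
\end{proof}

To each ball we attach a vector and a symmetric matrix,
\[
p_B=\int_Bp,\qquad U_B=\frac1{r_B}\int_B\operatorname{Sym}\big(p\otimes(x-x_B)\big),
\]
and we set $V_B=|U_B|^2/m_B$. In a merger, $p_i,U_i,V_i$ denote these quantities for $B_i$, and
\[
q_i=\frac{p_i}{m_i},\qquad\bar q=\sum_i\theta_iq_i,\qquad\Theta=\sum_im_i|q_i-\bar q|^2+\int_Gk,\qquad\Theta'=\Theta+\sum_i(1-\theta_i)V_i.
\]
We have $\sum_ip_i\otimes(x_i-x_B)=\sum_im_i(q_i-\bar q)\otimes(x_i-x_B)$ and $m_1(q_1-\bar q)=-\sum_{i\ge2}m_i(q_i-\bar q)$. Thus the Cauchy--Schwarz inequality, \eqref{Dsim} and \eqref{flux} yield
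\begin{equation}\label{merge}
|p_1-\theta_1p_B|+\Big|U_B-\sum_i\theta_iU_i\Big|\lesssim(\delta m_B\Theta)^{1/2}.
\end{equation}

\begin{lemma}\label{lem-sq}
We have $\displaystyle\sum_{\rm mergers}\Theta'+\ell\av{\sum_BV_B}\lesssim H$.
\end{lemma}

\begin{proof}
Let $q^*(x)$ be the supremum of $m_B^{-1}\int_B|p|$ over the balls of all levels that contain $x$, or zero if there are none. By \eqref{carl}, $q^*$ is dominated by the maximal function of $|p|/\varrho$ over these balls with respect to $\varrho\,dx$. The balls are nested or disjoint, so this maximal operator is of weak type $(1,1)$ with constant one, and is therefore bounded on $L^2(\varrho\,dx)$. By \eqref{basic},
\begin{equation}\label{doob}
\int q^*|p|\lesssim\int\frac{|p|^2}\varrho\lesssim H.
\end{equation}

Consider $F(L)=\sum_B|p_B|^2/m_B$ and $V(L)=\sum_BV_B$. Both are $O(H)$ by \eqref{basic} and \eqref{carl}. Between critical levels, $LF'(L)\le2\sum_Br_B\int_{\partial B}q^*|p|$. A merger changes $F$ by
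\[
\frac{|p_B|^2-|\sum_ip_i|^2}{m_B}-\sum_im_i|q_i-\bar q|^2\le2\int_Gq^*|p|-\sum_im_i|q_i-\bar q|^2.
\]
Adding up these changes and using \eqref{sweep} and \eqref{doob}, we get $\sum\Theta\lesssim H$.

Between critical levels, $L\partial_LU_B=-U_B+O(r_B\int_{\partial B}|p|)$. By \eqref{flux} and Young's inequality,
\[
LV'(L)\le-V(L)+C\sum_Br_B\int_{\partial B}k.
\]
At a merger, \eqref{merge} gives $V_B^{1/2}\le\sum_i\theta_i(\theta_iV_i)^{1/2}+C(\delta\Theta)^{1/2}$. Since $\sum\theta_i^2+\delta\le1$, the Cauchy--Schwarz inequality yields $V_B\le\sum_i\theta_iV_i+C\Theta$. Thus the merger changes $V$ by at most $C\Theta-\sum_i(1-\theta_i)V_i$. Adding up once more and using \eqref{sweep} proves the lemma.
\end{proof}

\subsection{The virial functionals}
For a vector $z$ and a symmetric matrix $U$ let
\[
\psi_0(z,U)=\tr U,\qquad\psi_1(z,U)=\tr U+|z|-\lambda_{\max}\Big(U+\frac{z\otimes z}{|z|}\Big),
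\]
where $\lambda_{\max}$ is the largest eigenvalue and the quotient is zero at $z=0$. Both functions are Lipschitz and positively homogeneous of degree one. They vanish for $U=0$, so $|\psi_j(z,U)|\lesssim|U|$.

Let $e=e(z,U)$ be a Borel choice of unit eigenvector for $\lambda_{\max}$, and let $\alpha$ be its angle with $z\neq0$. Projecting the eigenvalue equation onto $z^\perp$ gives $\lambda_{\max}\sin\alpha\le|U|$. Also $\lambda_{\max}\ge|z|-|U|$. Hence
\begin{equation}\label{transv}
|\Rs_ez|\le2|U|.
\end{equation}
Along a $C^1$ curve $(z(t),U(t))$ we have, for almost every $t$,
\begin{equation}\label{chain}
\frac d{dt}\psi_1(z,U)=\tr(\Rs_e\dot U)+b\cdot\dot z,\qquad b=b(z,U),\quad|b|\lesssim1.
\end{equation}
Indeed, $\lambda_{\max}(\mathsf M)\ge e\cdot\mathsf Me$ for every symmetric $\mathsf M$, with equality for the matrix at the given time. So the derivative, where it exists, can be computed with $e$ frozen. On $\{z=0\}$ we have $\dot z=0$ almost everywhere, and there we take $b=0$.

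Put $e_B=e(p_B,U_B)$, and define
\begin{gather*}
Z_j(t)=\av{\sum_Br_B\,\psi_j(p_B,U_B)},\qquad j=0,1,\\
X=\langle X_L\rangle,\qquad X_L=\sum_B\sum_N\int_B\big(|\nabla\bu_N|^2-|e_B\cdot\nabla\bu_N|^2\big).
\end{gather*}
Then $0\le X_L\le K$, and \eqref{basic} gives
\begin{equation}\label{Zb}
|Z_j|\lesssim\Lambda^2M^{3/2}H^{1/2}.
\end{equation}

\begin{lemma}\label{lem-jump}
For every merger and $\psi\in\{\psi_0,\psi_1\}$,
\[
\Big|r_B\psi(p_B,U_B)-\sum_ir_{B_i}\psi(p_i,U_i)\Big|\lesssim(D\Theta')^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\beta=(\delta m_B\Theta)^{1/2}+\sum_i\theta_i(1-\theta_i)|U_i|$. Since $\theta_i\le1/2$ for $i\ge2$, \eqref{merge} gives
\begin{align*}
\psi(p_B,U_B)&=\psi(p_B,\theta_1U_1)+O(\beta),\\
\sum_i\theta_i\psi(p_i,U_i)&=\theta_1\psi(\theta_1p_B,U_1)+O(\beta)=\theta_1^2\psi(p_B,U_1/\theta_1)+O(\beta).
\end{align*}
Each of the two main terms differs from $\theta_1^2\psi(p_B,\theta_1U_1)$ by $O(\theta_1(1-\theta_1^2)|U_1|)=O(\beta)$. As $\sum\theta_i(1-\theta_i)\le2\delta$, the Cauchy--Schwarz inequality gives $\beta\lesssim(\delta m_B\Theta')^{1/2}$. Multiply by $r_B$ and use \eqref{Dsim}.
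\end{proof}

\begin{lemma}\label{lem-Z}
The functions $Z_j$ are absolutely continuous. For almost every $t\in I$,
\begin{align*}
|Z_1'-2(X-2P)|&\le C\ell^{-1/2}(H+W)+o(1),\\
Z_0'+2(3P-K)&\le CW^{1/2}(K-X)^{1/2}+C\ell^{-1/2}(H+W)+o(1).
\end{align*}
\end{lemma}

\begin{proof}
At a non-critical level the optimal partition is locally constant in $t$. So $Z_j$ is continuous, by dominated convergence. The values of $L^2$ at which two partitions have equal cost are polynomials in $t$. Hence, away from finitely many times, the list of optimal partitions for $\Lambda<L<\Lambda^2$ is locally constant and the critical levels are smooth. There $Z_j$ is locally Lipschitz. Its derivative is the sum of a term due to the motion of the critical levels and a term in which the partitions are frozen. The bounds below make the derivative integrable, which gives absolute continuity.

Write $w_B=\dot x_B$, so that $\sum_Bm_B|w_B|^2\le W$.

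\emph{Motion of the critical levels.} For a merger set $\Xi=\sum_im_i|w_{B_i}-w_B|^2$. This is the amount by which the merger decreases $\sum_Bm_B|w_B|^2$, so the sum of $\Xi$ over all mergers is at most $W$. Moreover $|\dot D|\le2(D\,\Xi)^{1/2}$. By \eqref{D}, the level $L(t)$ of the merger satisfies $|\dot L|/L\le(\Xi/D)^{1/2}$. By Lemmas \ref{lem-jump} and \ref{lem-sq}, the total contribution to $Z_j'$ is bounded by
\[
\frac C\ell\sum_{\rm mergers}(\Xi\,\Theta')^{1/2}\lesssim\frac1\ell(WH)^{1/2}.
\]

\emph{Frozen partitions.} Each ball now moves rigidly with velocity $w_B$. Set $(\Rs_B,b_B)=(\mathrm{Id},0)$ if $j=0$, and $(\Rs_B,b_B)=(\Rs_{e_B},b(p_B,U_B))$ if $j=1$. By \eqref{chain}, the contribution is
\begin{equation}\label{frozen}
\int a\cdot\partial_tp-\av{\sum_Bw_B\cdot\Rs_Bp_B}+O\Big(\av{\sum_B|w_B|r_B\int_{\partial B}|p|}\Big),
\end{equation}
where
\[
a(x)=\av{\sum_B\big(\Rs_B(x-x_B)+r_Bb_B\big)\one_B(x)}.
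\]
The last term in \eqref{frozen} is $O((WH/\ell)^{1/2})$ by \eqref{flux} and \eqref{sweep}. For $j=1$ the middle term obeys the same bound, by \eqref{transv} and Lemma \ref{lem-sq}. For $j=0$ we use $|p_B|\le|p_B\cdot e_B|+2|U_B|$. By \eqref{carl},
\[
\sum_B\frac{|p_B\cdot e_B|^2}{m_B}\lesssim\sum_B\sum_N\int_B|e_B\cdot\nabla\bu_N|^2\le K-X_L.
\]
So in this case the middle term is $O(W^{1/2}(K-X)^{1/2}+(WH/\ell)^{1/2})$.

It remains to treat the first term. The field $a$ has compact support and $|a|\lesssim\Lambda^2M$. The distributional derivative of its summand is $\Rs_B\one_B$ plus a measure on $\partial B$ with density $O(r_B)$. By \eqref{sweep}, the average of these measures is a function bounded by $C/\ell$. Thus $a$ is Lipschitz and, by \eqref{bmo},
\[
\Big\|\nabla a-\av{\sum_B\Rs_B\one_B}\Big\|_{L^\infty}+\|\nabla a\|_{\BMO}\lesssim\frac1\ell.
\]
Since $\partial_tp_N\in C(I;L^1)$ and the series in Lemma \ref{lem-vir} converge uniformly, $\int a\cdot\partial_tp=\sum_N\int a\cdot\partial_tp_N+o(1)$. Now apply Lemma \ref{lem-vir} and \eqref{capture}. Up to an error $O(H/\ell)+o(1)$, the first term equals $2(X-2P)$ if $j=1$, because $\tr\Rs_B=2$. Up to the same error it is at most $2(K-3P)$ if $j=0$.
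\end{proof}

\subsection{Proof of Proposition \ref{key}}
Integrate the inequalities of Lemma \ref{lem-Z} over $I$ and use \eqref{W} and \eqref{Zb}. This gives \eqref{k1} and \eqref{k2} with $C_*=C\Lambda^2$, provided $\Lambda$ is large in terms of $\epsilon$, and then $N_1$ and $R$ are large enough.

To prove \eqref{k3}, fix a time with $H\le H_0$ and a dyadic $N_0\le N_1$. Here constants may also depend on $\omega,c$. We call a function $F$ of $L$ \emph{small} if
\[
\langle|F|\rangle\le C(H_0)N_0^{-1/4}+C(H_0,N_0)\ell^{-1/2}+o(1),
\]
and we write $\approx$ for equality up to a small function. Put
\[
\bg=T_{\le N_0}\bu,\qquad\bg_B=\min\{1,\dist(\cdot,B^c)\}\,\bg,\qquad\Sigma_L=\bigcup_B\{x\in B:\dist(x,\partial B)<1\}.
\]

If $\Sigma_L$ meets $B(z,1)$, then $B(z,2)$ is not contained in a ball of $\Bc_L$. Lemma \ref{lem-av}(b) therefore gives $\langle|\Sigma_L\cap B(z,1)|\rangle\lesssim1/\ell$ for every $z$. By the local Sobolev embedding, $h=|\bg|^2+|\nabla\bg|^2+|\bg|^4$ satisfies $\int\sup_{B(z,1)}h\,dz\le C(H_0,N_0)$. Hence $\int_{\Sigma_L}h\approx0$. Using also \eqref{capture} and $\|\bu-\bg\|_{L^4}\lesssim N_0^{-1/4}H_0^{1/2}$, we get
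\begin{equation}\label{split}
P\approx\sum_BP(\bg_B),\qquad Q(\bg)\approx\sum_BQ(\bg_B)+Q\Big(\bg-\sum_B\bg_B\Big)\ge\sum_BQ(\bg_B).
\end{equation}

The symbol $\sum_{N\le N_0}\chi_N(\xi+\eta)\chi_N(\eta)-\chi(\frac{\xi+\eta}{N_0})\chi(\frac\eta{N_0})$ belongs to $C_c^\infty$ and vanishes at $\xi=0$. Apply \eqref{CM} to it with $q=2$, together with \eqref{bmo} for suitable unimodular $c_B$. For any components $f,f'$ of $(\bu,\nabla\bu)$ we obtain
\[
\sum_B\Big|\int_B\Big(\sum_{N\le N_0}T_Nf\,\overline{T_Nf'}-T_{\le N_0}f\,\overline{T_{\le N_0}f'}\Big)\Big|\approx0.
\]
This has two consequences. First, since $\sum_{N>N_0}\|p_N\|_{L^1}\lesssim H_0/N_0$, we have $\sum_B|\Pi(\bg_B)-p_B|\approx0$. Also $\sum_B|U_B|\le(M\sum_BV_B)^{1/2}\approx0$ by Lemma \ref{lem-sq}. So \eqref{transv} yields
\begin{equation}\label{align}
\sum_B|\Rs_{e_B}\Pi(\bg_B)|\approx0.
\end{equation}
Second, if $X_L^{\rm hi}$ is the part of $X_L$ with $N>N_0$, then
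\begin{equation}\label{hi}
X':=\sum_BK^\perp_{e_B}(\bg_B)\approx X_L-X_L^{\rm hi},\qquad0\le X_L^{\rm hi}\le K-K(\bg)\approx Q-Q(\bg).
\end{equation}

Let $Y'=\sum_BY_{e_B}(\bg_B)$, so that $0\le Y'\le C(H_0)$. By \eqref{split}--\eqref{hi}, we have $X'\le X_L$ and $Y'\le Q-X_L$ up to small functions. Lemma \ref{lem-var} gives $4d\sum_BP(\bg_B)\le X'Y'$. Hence $4dP\le X_L(Q-X_L)$ up to a small function. By concavity, $\langle X_L(Q-X_L)\rangle\le X(Q-X)$. We obtain \eqref{k3} by choosing $N_0$ and then $\Lambda$ in terms of $\epsilon,H_0,\omega,c$, and finally $N_1$ and $R$. \qed

\section{Scattering criterion}\label{sec:crit}

The next statement is a variant of the criteria in \cite{DM} and \cite[Section 4]{ADF}, and is proved in the same way.

\begin{proposition}\label{crit}
Let $\bu$ be a global solution, bounded in $H^1$. If $T^{-1}\int_0^TP\,dt\to0$ as $T\to\infty$, then $\bu$ scatters forward in time.
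\end{proposition}

\begin{proof}
Constants here depend on the $H^1$ bound. Given $\tau,\epsilon>0$, there are arbitrarily large $T$ with $\int_{T-\tau}^TP\,dt\le\epsilon$. Write $\Sc(-T)\bu(T)=\bu_0+h_1+h_2$, where $h_1$ and $h_2$ are the Duhamel integrals over $[0,T-\tau]$ and $[T-\tau,T]$. Each is a difference of two values of $\Sc(-t)\bu(t)$, so each is bounded in $H^1$.

We estimate the three free evolutions in $L^4_tL^6_x([T,\infty)\times\R^3)$. That of $\bu_0$ tends to zero as $T\to\infty$. The nonlinearity is bounded in $L^1_x$, so the dispersive estimate gives $\|\Sc(t)h_1\|_{L^\infty}\lesssim(t-T+\tau)^{-1/2}$. Interpolating with the Strichartz bound in $L^4_tL^3_x$, we see that $h_1$ contributes $O(\tau^{-1/8})$. By the dual Strichartz estimate,
\[
\|h_2\|_{L^2}\lesssim\|\bu\|^3_{L^{24/5}_tL^4_x([T-\tau,T]\times\R^3)}\lesssim\epsilon^{5/8}.
\]
So $h_2$ contributes at most $C\|h_2\|_{\dot H^{1/2}}\lesssim\epsilon^{5/16}$. Lemma \ref{lem-small} applies once $\tau$ is large, $\epsilon$ is small and $T$ is large.
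\end{proof}

\section{Proofs of the main Theorems}\label{sec:main}

Suppose that $\sigma:=d-S>0$. If $4dP\le X(Q-X)+\epsilon$ with $0\le\epsilon\le2d\sigma$, and $Y:=Q-X$, then
\begin{equation}\label{prod}
(2d-X)(2d-Y)=4d^2-2dQ+XY\ge4d\sigma-\epsilon\ge2d\sigma.
\end{equation}
The two factors add up to $4d-Q$, so both have the sign of $4d-Q$.

\subsection{Proof of the scattering result}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By \eqref{trap}, $Q<4d$ at all times and $\sigma\le d$. Hence the solution is global and $H\le H_0$ for some $H_0$. Apply Proposition \ref{key} on $[0,T]$ with $\epsilon\le2d\sigma$. Since $0<2d-X\le2d$, \eqref{prod} gives $Y\le2d-\sigma$. Thus $4dP\le(2d-\sigma)X+\epsilon$. Integrating and using \eqref{k1},
\[
2\sigma\int_0^TP\,dt\le2d\Ec+\epsilon T\le(2dH_0+1)\epsilon T+4dC_*M^{3/2}H_0^{1/2}.
\]
Divide by $T$, let $T\to\infty$, and then let $\epsilon\to0$. Proposition \ref{crit} gives scattering forward in time. For negative times apply this to $\overline\bu(-t)$, with $-c$ in place of $c$.
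\end{proof}

\subsection{Proof of the blow-up results}

\begin{proof}[Proof of Theorem \ref{apriori}]
Apply Proposition \ref{key} on a compact interval $I$, with $(\omega,c)=(0,0)$ and $H_0=1$. Since $K-2P\le2E_+$, \eqref{k1} gives $\int_I(K-X)\le2E_+|I|+\Ec$. For the same reason $H\le3(3P-K)+8E_++M$. By \eqref{k2} and Young's inequality,
\[
\Hc\le C(E_++M)|I|+C\Ec,
\]
with $C$ independent of $\epsilon$. Fix $\epsilon=1/(2C)$ and take $I=[t_*-s,t_*+s]$ with $s\le2\tau$. For a suitable $C'=C'(\mu,\gamma)$, the nondecreasing function
\[
z(s)=\int_{t_*-s}^{t_*+s}H\,dt-C'(E_++M)\tau
\]
then satisfies $z\le C'M^{3/2}(z')^{1/2}$. If $z(\tau)>0$, it follows that $-(1/z)'\ge(C')^{-2}M^{-3}$ on $[\tau,2\tau]$. Hence $z(\tau)\le(C')^2M^3/\tau$ in all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By \eqref{trap}, $Q>4d$ at all times. Suppose that the solution exists on $[t_*-4\tau,t_*+4\tau]$ with $\tau\ge1$. We shall bound $\tau$.

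By Theorem \ref{apriori}, $\int_{t_*-2\tau}^{t_*+2\tau}H\,dt\le C_1\tau$ with $C_1=C_1(M,E,\mu,\gamma)$. Choose $t_0\in[t_*-2\tau,t_*-\tau]$ and $t_1\in[t_*+\tau,t_*+2\tau]$ at which $H\le C_1$. Apply Proposition \ref{key} on $I=[t_0,t_1]$ with
\[
\epsilon=\sigma\min\{2d,1/C_1\},\qquad H_0=C_1C_2/\sigma,\qquad\text{where }C_2=2d+|c||\Pi|.
\]
Note that $2P-X=Y-2S$. When $H\le H_0$, \eqref{prod} gives $Y>2d$, and so $2P-X>2\sigma$. The remaining times in $I$ have measure at most $C_1\tau/H_0$. At those times $X\le K$ gives $Y\ge-|c||\Pi|$, and so $2P-X\ge2\sigma-C_2$. Since $|I|\ge2\tau$, \eqref{k1} yields
\[
3\sigma\tau\le\int_I(2P-X)\,dt\le\Ec\le\sigma\tau+2C_*M^{3/2}C_1^{1/2}.
\]
Therefore $T_-+T_+\le8\max\{1,C_*M^{3/2}C_1^{1/2}/\sigma\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\bu_0\neq0$. The sharp Gagliardo--Nirenberg inequality (\cite{OP}; see \cite[Section 2.2]{ADF}) states that $P\le(3\sqrt3m_0)^{-1}K^{3/2}M^{1/2}$ on $H^1$. For $\omega>0$ and $c=0$ we have
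\[
K^{3/2}(\omega M)^{1/2}\le\tfrac{3\sqrt3}{16}(K+\omega M)^2\le\tfrac{3\sqrt3}{16}Q^2,
\]
so $d\ge m_0\sqrt\omega$. Now evaluate all functionals at $\bu_0$, and take $\omega=m_0^2/M^2$. Then $S=E+m_0^2/(2M)<m_0^2/M\le d$.

If $KM<3m_0^2$, then $P\le K/3<\omega M$. Hence $4P<Q$, and so $Q<4S<4d$.

Conversely, suppose that $Q<4d$. Lemma \ref{lem-var} allows us to use \eqref{prod} with $X=K_e^\perp$ and $\epsilon=0$. It gives $Y<2d$, and hence $2P\le K_e^\perp$, for every $e$. Summing over an orthonormal basis, we get $3P\le K$. Thus $E\ge K/6\ge0$ and $KM\le6EM<3m_0^2$. So either blow-up hypothesis forces $Q>4d$, and Theorem \ref{main} applies in all cases.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem-cl} and \ref{lem-av}}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem-cl}]
For disjoint nonempty sets $A,A'$ of indices,
\begin{equation}\label{two}
f(A)+f(A')-f(A\cup A')=\frac{m_Am_{A'}}{m_A+m_{A'}}\Big(L^2(m_A+m_{A'})^2-|x_A-x_{A'}|^2\Big).
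\end{equation}
For two clusters the left side is nonpositive, which proves (a).

For $\emptyset\ne F\subset A$ write $F\prec A$ if $B(x_F,Lm_F)\subset B(x_A,Lm_A)$, that is, if $|x_F-x_A|\le L(m_A-m_F)$. This relation is transitive. For $F\ne A$ it is equivalent to $|x_F-x_{A\setminus F}|\le Lm_A$. Splitting a cluster cannot lower the cost. So \eqref{two} shows that $F\prec A$ for every nonempty subset $F$ of a cluster $A$. In particular, each point lies in the ball of its cluster.

(b) We use an uncrossing argument of the kind familiar for submodular functions, cf.\ \cite{Nar}. We claim that if $F=A\cap A'\neq\emptyset$, $F\prec A$ and $F\prec A'$, then
\begin{equation}\label{sub}
A\prec A\cup A',\qquad f(A\cup A')+f(F)\le f(A)+f(A').
\end{equation}
We may assume that $F'=A'\setminus A$ is nonempty. Put $s=|x_{F'}-x_F|\le Lm_{A'}$ and $h=L(m_A-m_F)$. Then $s':=|x_{F'}-x_A|\le s+h\le Lm_{A\cup A'}$, which is the first assertion. Moreover,
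\[
L^2m_{A\cup A'}^2-s'^2\ge(Lm_{A'}+h)^2-(s+h)^2\ge L^2m_{A'}^2-s^2\ge0,\qquad\frac{m_A}{m_A+m_{F'}}\ge\frac{m_F}{m_F+m_{F'}}.
\]
Thus \eqref{two} is at least as large for the pair $(A,F')$ as for the pair $(F,F')$. This is the second assertion.

Among the optimal partitions at a critical level, $\Pc^+$ has the largest value of $\sum m_A^3$. Let $A\in\Pc^-$, and let $A_1,\dots,A_n$ be the members of $\Pc^+$ that meet $A$. Apply \eqref{sub} successively to the pairs $(A\cup A_1\cup\dots\cup A_{i-1},A_i)$. Their intersection is $A\cap A_i$, and the hypotheses hold by induction and transitivity. We obtain
\[
f(A_1\cup\dots\cup A_n)\le\sum_if(A_i)+f(A)-\sum_if(A\cap A_i)\le\sum_if(A_i),
\]
where the last step uses the optimality of $\Pc^-$. If $n\ge2$, uniting the $A_i$ would give an optimal partition with larger $\sum m_A^3$. Hence $n=1$, and $\Pc^-$ refines $\Pc^+$. The inclusion $B_i\subset B$ is the relation $\prec$. Both partitions are optimal, so each merger separately leaves the cost unchanged, and this is \eqref{D}.

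(c) Let $A$ be a cluster with ball $B(x_0,r)$. Let $F\subset A$ consist of the points within distance $s$ of the boundary, and put $y=Lm_F\le r$. We claim that $y\le3s$. We may assume that $s<r$ and $F\neq\emptyset$. Singletons have negative cost, so optimality gives
\[
0\le f(A\setminus F)-f(A)\le m_F\big(r^2-ry+y^2/3-(r-s)^2\big).
\]
Hence $\frac23ry\le2rs$, as claimed.

Next consider the points not in $A$ with $|y_j-x_0|\le r+s$. We now also allow $A=\emptyset$, $r=0$ and $x_0\notin\Omega_L$. Each such point lies within distance $s$ of the boundary of its own ball, because that ball is disjoint from $\{|x-x_0|\le r\}$. By (a) and a comparison of volumes, at most $27$ of these balls have radius at least $r+s$. By the claim, each of them contributes mass at most $3s/L$.

Let $F$ now be the set of the remaining points, and $y=Lm_F$. Transfer $F$ to $A$. The cost of $A$ increases by at most $m_F((r+s)^2-r^2-ry-y^2/3)$. The cost of a cluster $A'$ with ball $B(x',r')$, $r'<r+s$, increases by at most
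\[
\sum_{j\in F\cap A'}m_{\{j\}}\big(r'^2-|y_j-x'|^2\big)\le2(r+s)s\,m_{F\cap A'}.
\]
Optimality gives $ry+y^2/3\le4rs+3s^2$, and so $y\le4s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-av}]
(a) The sets $\Omega_L$ increase with $L$. Between critical levels each ball has a fixed center and $dr_B=r_B\,dL/L$. A merger adds the set $G$. Thus the left side of \eqref{sweep} is at most $\int_{\Omega_{\Lambda^2}}h$.

(b) Let $L\le L'$ and $B\in\Bc_L$. The cluster of $B$ is contained in that of some $B'\in\Bc_{L'}$, and the relation $\prec$ at level $L'$ gives $(L'/L)B\subset B'$. Let $s$ be the radius of $O$. Let $L_*$ be the infimum of the levels at which a ball of radius at least $s$ meets $O$, with $L_*=\Lambda^2$ if there is none. The triple of such a ball contains $O$, so $\kappa(L)=0$ for $L>3L_*$.

If $L<L'<L_*$, the balls of $\Bc_{L'}$ that meet $O$ are disjoint and lie in $3O$. Since $m\mapsto m^3$ is superadditive, $|O\cap\Omega_L|\le(L/L')^3|3O|$. Hence $\kappa(L)\le27(L/L_*)^3$ for $L<L_*$, and $\ell\langle\kappa\rangle\le9+\log3$. The mean oscillation of $\sum_Bc_B\one_B$ on $O$ is at most $2\kappa(L)$, which gives \eqref{bmo}.

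(c) Let $\Sigma=\{\dist(\cdot,\partial B)\le s\}$ and $s'=s+1/N$. We have $|\Sigma\cap B(y,\tau)|\lesssim\min\{s,\tau\}\tau^2$ for all $y$ and $\tau$. Therefore
\[
\one_\Sigma*\phi_N(y)\lesssim\frac s{s'}\Big(1+\frac{\dist(y,\partial B)}{s'}\Big)^{-2}.
\]
Integrate against $\nu$ and use Lemma \ref{lem-cl}(c) on dyadic shells. This gives the first estimate. The second follows on dividing by $s$ and letting $s\to0$. The third follows from Lemma \ref{lem-cl}(c) with $\Gamma$ a point.
\end{proof}

\section{Virial identity}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem-vir}]
Let $-\mathbf F$ be the right side of \eqref{SNLS}, and let $\mathcal A=a\cdot\nabla+\frac12\dv a$. The smooth function $\bu_N$ solves the linear system with right side $-T_N\mathbf F$. The usual computation (see \cite[Appendix B]{ADF}) gives
\[
\int a\cdot\partial_tp_N=2\int\partial_ja_k\RE(\partial_j\overline\bu_N\cdot\partial_k\bu_N)-\frac12\int(\dv a)\Delta|\bu_N|^2-2\RE\int\overline{T_N\mathbf F}\cdot\mathcal A\bu_N.
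\]
Since $\bu\in C(I;H^1)$ and $\mathbf F\in C(I;L^2)$, the sums over $N$ converge uniformly as stated.

The function $|\bu_N|^2$ has spectrum in $\{|\xi|\le4N\}$. The kernel of $\Delta T_{\le4N}$ has mean zero, so $\|\Delta T_{\le4N}\dv a\|_{L^\infty}\lesssim N^2\|\nabla a\|_{\BMO}$. Hence the middle terms add up to $O(\|\nabla a\|_{\BMO}H)$.

For the last terms, note that $\RE(\overline{\mathbf F}\cdot\partial_j\bu)=\partial_j\Nc(\bu)$ and $\RE(\overline{\mathbf F}\cdot\bu)=4\Nc(\bu)$. Thus $\RE\int\overline{\mathbf F}\cdot\mathcal A\bu=\int(\dv a)\Nc(\bu)$. As $\|\mathbf F\|_{L^{4/3}}\|\bu\|_{L^4}\lesssim H$, it suffices to show that
\begin{equation}\label{comm}
\Big\|\mathcal Af-\sum_NT_N\mathcal AT_Nf\Big\|_{L^4}\lesssim\|\nabla a\|_{\BMO}\|f\|_{L^4},\qquad f\in H^1.
\end{equation}
As a bilinear operator in $(a_j,f)$, the expression on the left has symbol $i(\eta_j+\xi_j/2)\mathfrak m(\xi,\eta)$, where
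\[
\mathfrak m(\xi,\eta)=1-\sum_N\chi_N(\xi+\eta)\chi_N(\eta)=\frac12\sum_N\big(\chi_N(\xi+\eta)-\chi_N(\eta)\big)^2.
\]
The first formula shows that $|\partial^\alpha\mathfrak m|\le C_\alpha(1+|\xi|+|\eta|)^{-|\alpha|}$. The second shows that $\mathfrak m$ vanishes to second order at $\xi=0$. Write $\mathfrak m=\sum_k\xi_k\mathfrak m_k$, using a homogeneous partition of unity to combine the choices
\[
\mathfrak m_k=\frac{\xi_k}{|\xi|^2}\,\mathfrak m\quad\text{on }|\xi|\ge|\eta|/2,\qquad\mathfrak m_k=\int_0^1(\partial_{\xi_k}\mathfrak m)(s\xi,\eta)\,ds\quad\text{on }|\xi|\le|\eta|.
\]
The symbols $(\eta_j+\xi_j/2)\mathfrak m_k$ satisfy the hypotheses of \eqref{CM}. Applying it to $(\partial_ka_j,f)$ with $q=4$ proves \eqref{comm}.
\end{proof}

\end{document}
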